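\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{ltheorem}{Theorem}
\renewcommand{\theltheorem}{\Alph{ltheorem}}
\newtheorem*{theoremb}{Theorem B}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\PP{\mathbb P}
\def\CC{\mathbb C}
\def\hx{{\hat x}}
\def\hy{{\hat y}}
\def\hf{{\hat f}}
\def\hmu{{\hat\mu}}
\def\cT{\mathcal T}
\def\cV{\mathcal V}
\def\cG{\mathcal G}
\def\GL{\operatorname{GL}}
\def\Sym{\operatorname{Sym}}

\title[Exponents of holomorphic endomorphisms]{On the simplicity and rigidity of the Lyapunov spectrum of holomorphic endomorphisms of projective spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

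\begin{abstract}
We study the Lyapunov exponents of the equilibrium measure of a holomorphic endomorphism of $\PP^k$ of degree $d\ge2$. We prove that if all the exponents are equal, then the map is a Latt\`es example or preserves an algebraic field of subspaces or of quadric cones. We give a pinching and twisting criterion for simplicity of the spectrum, and deduce that simplicity holds on an open and dense set and for almost every endomorphism. On $\PP^2$ we show that the smallest exponent equals $\frac12\log d$ exactly when the map is a Latt\`es example or acts as a Latt\`es map on a pencil of curves. This answers a question of Dujardin.
\end{abstract}

\maketitle

\section{Introduction}

Furstenberg \cite{Fu} discovered that the extremal Lyapunov exponents of a product of independent random matrices can coincide only for an algebraic reason: the matrices must preserve a conformal structure or a finite family of subspaces. Conditions for the spectrum to be \emph{simple}, meaning that all the exponents are distinct, were later found by Guivarc'h and Raugi \cite{GR} and by Gol'dsheid and Margulis \cite{GM}. Through the invariance principle \cite{L2,AV}, this theory was carried to cocycles over hyperbolic systems, where its hypotheses became known as pinching and twisting \cite{BV,V}.

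Derivative cocycles are harder, since they cannot be changed independently of the base. Obata and Poletti \cite{OP} obtained positive exponents for conservative skew products by combining the invariance principle with a pinching periodic fiber and a local perturbation that creates twisting. See \cite{MOP} for related results on simplicity.

Here we consider a setting with no local perturbations at all. Let $f$ be a holomorphic endomorphism of $\PP^k=\PP^k(\CC)$ of degree $d\ge2$, with $k\ge2$. Let $T_f$ be its Green current and $\mu=T_f^k$ its equilibrium measure, which is the measure of maximal entropy. Briend and Duval \cite{BrD} proved that the exponents of $\mu$ satisfy
\begin{equation}\label{e.bd}
\lambda_1\ge\dots\ge\lambda_k\ge\tfrac12\log d .
\end{equation}
All these inequalities are equalities if and only if $f$ is a \emph{Latt\`es example}, that is, a finite quotient of an affine map of a complex torus \cite{BL,BD,Du}. For $k=1$ this is due to Ledrappier and Zdunik \cite{L1,Z}. What happens when only some of the inequalities in \eqref{e.bd} are equalities? To our knowledge it was not known which maps have equal exponents, even on $\PP^2$, nor whether a typical endomorphism has simple spectrum.

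A \emph{multi-distribution} is an algebraic subvariety $Y$ of the bundle of $p$-planes tangent to $\PP^k$, with $0<p<k$, whose fiber $Y_x$ over a generic point is finite and non-empty. It is \emph{preserved} by $f$ if $Df(x)Y_x=Y_{f(x)}$ for generic $x$. On $\PP^2$ it is called a \emph{foliation} if $\#Y_x=1$ and a \emph{$2$-web} if $\#Y_x=2$. A \emph{field of quadric cones} is a rational section of $\PP(\Sym^2T^*\PP^k)$. Our first result is a version of Furstenberg's theorem.

\begin{ltheorem}\label{t.A}
If $\lambda_1=\lambda_k$, then $f$ is a Latt\`es example, or it preserves a multi-distribution or a field of quadric cones. If $k=2$, then $f$ is a Latt\`es example or preserves a foliation or a $2$-web.
\end{ltheorem}

Product maps $(P(z),P(w))$ and symmetric squares of rational maps show that foliations and $2$-webs do occur. Endomorphisms of $\PP^2$ that preserve foliations or webs are very special, and are described in \cite{DJ,FP}.

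The next theorem concerns the whole spectrum. Its hypotheses are defined in section~\ref{s.prelim}.

\begin{ltheorem}\label{t.B}
A pinching and twisting endomorphism has simple Lyapunov spectrum.
\end{ltheorem}

Let $\mathcal H_d$ be the space of endomorphisms of $\PP^k$ of degree $d$.

\begin{ltheorem}\label{t.C}
For all $k,d\ge2$, the set of $f\in\mathcal H_d$ with simple Lyapunov spectrum has full Lebesgue measure and contains an open and dense set.
\end{ltheorem}

We now turn to the last inequality in \eqref{e.bd}, for $k=2$. Dujardin \cite{Duj} showed that $\lambda_2=\frac12\log d$ when $\mu$ is absolutely continuous with respect to the trace measure of $T_f$. He asked whether such maps, other than Latt\`es examples, have a one-dimensional Latt\`es factor. Dupont and Tapiero \cite{DT} studied a product formula for $\mu$ in this situation. From that formula Tapiero \cite{Ta} obtained an invariant foliation near the support of $T_f$, away from the exceptional set, and a pencil under the assumption that the foliation extends across that set. We need only the value of the exponent. A \emph{pencil} is a non-constant rational map $R:\PP^2\dashrightarrow\PP^1$ with irreducible generic fiber.

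\begin{ltheorem}\label{t.D}
An endomorphism of $\PP^2$ satisfies $\lambda_2=\frac12\log d$ if and only if it is a Latt\`es example, or there are a pencil $R$ and a Latt\`es map $h$ of $\PP^1$ such that $R\circ f=h\circ R$.
\end{ltheorem}

\begin{corollary}\label{c.main}
If an endomorphism of $\PP^2$ has no periodic curve, then $\lambda_1>\lambda_2>\frac12\log d$.
\end{corollary}

The scheme of proof is that of \cite{OP}. A degenerate spectrum produces measures on a projective bundle that are invariant under holonomies, and pinching and twisting rule them out. Two changes are needed. First, there is no bunching, so we define holonomies only on one Oseledets space, in the spirit of \cite{BDM,EM}. Second, twisting cannot be created by hand. Instead we prove that any invariant object which is holomorphic on one ball is rational (theorem~\ref{t.rational}), so that a failure of twisting is algebraic.

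\section{Preliminaries and precise statements}\label{s.prelim}

\subsection{The equilibrium measure}
We use the following facts, see \cite{DS2}. The current $T_f$ has continuous local potentials, $f^*T_f=d\,T_f$ and $f^*\mu=d^k\mu$. The measure $\mu$ is mixing, $\log\|Df^{-1}\|$ is $\mu$-integrable, and $\mu$ gives no mass to proper complex analytic subsets of open sets. In particular, a holomorphic identity that holds on a subset of positive measure of a ball holds on the whole ball.

Let $\hf$ be the shift on the space of orbits $\hx=(x_n)_{n\in\mathbb Z}$, and let $\hmu$ be the invariant lift of $\mu$. It is mixing. Its conditional measure $\hmu_x$ on the orbits with $x_0=x$ chooses successive preimages uniformly. A \emph{typical} point is a point of a full measure set on which the almost sure statements in use hold.

We will use a standard fact on coboundaries \cite{LS}. If $\theta$ preserves a probability, $\phi$ is measurable, and $\phi\circ\theta-\phi$ has integrable positive or negative part, then $\phi\circ\theta-\phi$ is integrable and has zero integral.

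\subsection{Inverse branches}
An \emph{inverse branch of order $n$} on a ball is a holomorphic map $g$ with $f^n\circ g=\operatorname{id}$. Distinct branches of the same order have disjoint images, and $\mu(g(U))=d^{-kn}\mu(U)$.

Put $\kappa=\frac14\log d$. Fix finitely many bounded affine charts and $\delta>0$ such that every set of diameter at most $\delta$ lies well inside one of them. For a ball $B$, let $\Omega_B$ be the set of sequences $\omega=(g_n)_{n\ge0}$ of inverse branches on $2B$ such that
\[
f\circ g_{n+1}=g_n,\qquad \operatorname{diam}g_n(2B)\le\delta e^{-\kappa n}.
\]
To $(y,\omega)\in B\times\Omega_B$ we associate the orbit with $y_{-n}=g_n(y)$. This identifies $B\times\Omega_B$ with a set of orbits $S_B$. Counting the admissible branches of each order gives
\begin{equation}\label{e.product}
\hmu|_{S_B}=\mu|_B\times P_B ,
\end{equation}
where $P_B$ is a measure on $\Omega_B$ of total mass $\hmu_x(S_B)$, for almost any $x\in B$. The sequences with a prescribed $g_n$ have $P_B$-measure at most $d^{-kn}$.

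Since $\kappa<\lambda_k$, almost every $\hx$ belongs to $S_B$ for all small balls $B$ centered at $x_0$ \cite{BrD,BDM}. If $\hx=(x_0,\omega)$, we write $\hx[y]=(y,\omega)$. By \eqref{e.product} and Fubini's theorem, \emph{for typical $\hx$ the orbit $\hx[y]$ is typical for $\mu$-almost every $y$ near $x_0$.}

Let $\cG_n(B)$ be the set of inverse branches of order $n$ on $2B$ whose image lies in $\frac12B$. Each $g\in\cG_n(B)$ has a fixed point $p$, which is a repelling periodic point of $f$, and $g^m\to p$ exponentially fast on $B$.

\begin{lemma}\label{l.returns}
For $\mu$-almost every $x$ and every small ball $B$ centered at $x$, there is $c>0$ such that $\#\cG_n(B)\ge c\,d^{kn}$ for all large $n$.
\end{lemma}
\begin{proof}
For such $B$ the set $S'=\frac14B\times\Omega_B$ has positive measure. By mixing, $\hmu(S'\cap\hf^nS')\ge c>0$ for large $n$. For large $n$, every orbit in this intersection follows a branch of $\cG_n(B)$. Each branch accounts for a mass of at most $d^{-kn}$.
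\end{proof}

The following construction is that of Ledrappier and Strelcyn \cite{LS}.

\begin{lemma}\label{l.partition}
There are a ball $B$, with $\hmu(S_B)>0$, and a measurable partition $\eta$ such that:
\begin{enumerate}
\item[(a)] $\hf^{-1}\eta$ refines $\eta$, and $\hf^{-n}\eta$ converges to the partition into points;
\item[(b)] for typical $\hx$, the atom $\eta(\hx)$ contains $\hx[y]$ for all $y$ near $x_0$;
\item[(c)] $\eta(\hx)$ lies in a set $\hf^n(B\times\{\omega\})$, where $n\ge0$ is the first time with $\hf^{-n}\hx\in S_B$. The conditional measure of $\hmu$ on it is the normalized restriction of $\hf^n_*(\mu\times\delta_\omega)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose the radius of $B$ so that $\sum_n\mu\{\operatorname{dist}(\cdot,\partial B)\le\delta e^{-\kappa n}\}<\infty$ and $\mu(\partial B)=0$. Almost every radius has this property. Let $\xi$ be the partition into the sets $B\times\{\omega\}$ and the complement of $S_B$, and put $\eta=\bigvee_{n\ge0}\hf^n\xi$. Property (a) follows from recurrence and the contraction of the branches.

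By Borel--Cantelli, for typical $\hx$ there is a ball $U\ni x_0$ none of whose images by the branches along $\hx$ meets $\partial B$. Branches that agree at one point agree everywhere. Hence for each $n$ the set $\hf^{-n}\{\hx[y]:y\in U\}$ lies in one element of $\xi$, which is (b). The same argument shows that each $B\times\{\omega\}$ meets, modulo zero, only countably many atoms of $\hf^{-n}\eta$. So (c) follows from \eqref{e.product}.
\end{proof}

\subsection{Structures and restatement of theorem B}
A \emph{tensor bundle} $\cV$ is the bundle associated to $T\PP^k$ by a rational representation of $\GL(k,\CC)$. The derivative acts on it off the critical set.

\begin{definition}
A \emph{structure} is a measurable field of subspaces $s(x)\subset\cV_x$ with $Df(x)s(x)=s(f(x))$ almost everywhere. It is \emph{holomorphic} if, on some ball of positive measure, it agrees almost everywhere with a holomorphic subbundle. It is \emph{rational} if it agrees almost everywhere with a rational section of the Grassmann bundle of $\cV$.
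\end{definition}

A family of $N$ tangent $p$-planes is encoded by the product of its Pl\"ucker vectors, which spans a line in $\Sym^N\Lambda^pT_x$. Thus a rational structure of this kind is a multi-distribution preserved by $f$.

\begin{definition}
The map $f$ is \emph{pinching} if, at each repelling periodic point, the multipliers $\chi_1,\dots,\chi_k$ are such that $\log|\chi_1|,\dots,\log|\chi_k|$ are linearly independent over $\mathbb Q$. It is \emph{twisting} if it preserves no multi-distribution.
\end{definition}

\begin{theoremb}
If $f$ is pinching and twisting, then $\lambda_1>\lambda_2>\dots>\lambda_k$.
\end{theoremb}

\section{Holonomies and the invariance principle}

Fix $1\le j\le k$ and let $A=\Lambda^jDf$ act on $\cT=\Lambda^jT\PP^k$. Its top exponent is $\vartheta=\lambda_1+\dots+\lambda_j$. Let $E_\hx\subset\cT_{x_0}$ be the Oseledets space of $\vartheta$, and let $F_{x_0}$ be the sum of the other Oseledets spaces. The latter consists of the vectors whose forward exponent is less than $\vartheta$, so it depends only on $x_0$.

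\subsection{Holonomies}
Let $\hx=(x_0,\omega)\in S_B$. We identify the fibers of $\cT$ over $g_n(2B)$ by means of one of our charts.

\begin{proposition}\label{p.hol}
Let $\hx\in S_B$ be typical, $y\in2B$ and $\hy=\hx[y]$. For $u\in E_\hx$ the limit
\[
H_{\hx,y}u=\lim_{n\to\infty}A^n(y_{-n})A^{-n}(\hx)u
\]
exists. It is the unique $v\in\cT_y$ such that
\begin{equation}\label{e.char}
\|A^{-n}(\hy)v-A^{-n}(\hx)u\|=O(e^{-(\vartheta+\kappa/2)n}).
\end{equation}
The map $H_{\hx,y}$ is injective and depends holomorphically on $y$.
\end{proposition}
\begin{proof}
Let $\varepsilon=\kappa/4$. For $0\le i\le n$ put $P_{i,n}(y)=A^{n-i}(y_{-n})$ and $u_n=A^{-n}(\hx)u$. By the Oseledets--Pesin reduction,
\[
\|P_{i,n}(x_0)\|\le Ce^{\varepsilon i}e^{(\vartheta+\varepsilon)(n-i)},\qquad \|u_n\|\le Ce^{-(\vartheta-\varepsilon)n}.
\]
The matrices $\Delta_l=A(y_{-l})-A(x_{-l})$ have norm $O(e^{-\kappa l})$, and
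\begin{equation}\label{e.duhamel}
P_{i,n}(y)=P_{i,n}(x_0)+\sum_{l=i+1}^nP_{i,l-1}(y)\,\Delta_l\,P_{l,n}(x_0).
\end{equation}
So $p_n=e^{-(\vartheta+\varepsilon)(n-i)}\|P_{i,n}(y)\|$ satisfies $p_n\le Ce^{\varepsilon i}+C\sum_{l=i+1}^np_{l-1}e^{-(\kappa-\varepsilon)l}$. Gronwall's lemma gives $p_n\le C'e^{\varepsilon i}$.

Now apply \eqref{e.duhamel} to $u_n$. The term of index $l$ is $P_{i,l-1}(y)\Delta_lu_l$, which is $O(e^{-\vartheta i}e^{-\kappa l/2})$. Hence $v_i=\lim_nP_{i,n}(y)u_n$ exists, uniformly in $y$, and $\|v_i-u_i\|=O(e^{-(\vartheta+\kappa/2)i})$. Since $v_i=A^{-i}(\hy)v_0$, this is \eqref{e.char}. Uniqueness follows from $\|P_{0,n}(y)\|=O(e^{(\vartheta+\varepsilon)n})$. If $v_0=0$, then \eqref{e.char} forces $u=0$.
\end{proof}

Condition \eqref{e.char} does not depend on the charts. It shows that, if $\hy$ is also typical, then $H_{\hx,y}$ maps $E_\hx$ onto $E_\hy$. It also shows that these maps compose transitively and commute with $A$. They therefore extend to isomorphisms $H_{\hx,\hy}$ between typical points of one atom of $\eta$. By lemma~\ref{l.partition}(c), for fixed $\hx$ these are bounded on the atom.

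\subsection{The invariance principle}
We use the following form of the principle.

\begin{theorem}[Ledrappier \cite{L2}]\label{t.led}
Let $\theta$ be an invertible ergodic transformation of a Lebesgue probability space. Let $\mathcal B$ be a $\sigma$-algebra with $\theta^{-1}\mathcal B\subset\mathcal B$ whose iterates generate. Let $M$ be a $\mathcal B$-measurable linear cocycle with $\log\|M^{\pm1}\|$ integrable and with only one Lyapunov exponent. Then every invariant measurable family of probabilities on the projective fibers is $\mathcal B$-measurable.
\end{theorem}

Fix a measurable family of probabilities $m_\hx$ on $\PP(E_\hx)$ with $A_*m_\hx=m_{\hf\hx}$. Such a family exists by the usual compactness argument.

\begin{proposition}\label{p.su}
For typical $\hx$ the following hold.
\begin{enumerate}
\item[(s)] The image $\bar m_{x_0}$ of $m_\hx$ in $\PP(\cT_{x_0}/F_{x_0})$ depends only on $x_0$.
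\item[(u)] $m_{\hx[y]}=(H_{\hx,y})_*m_\hx$ for $\mu$-almost every $y$ near $x_0$.
\end{enumerate}
\end{proposition}
\begin{proof}
For (s), apply theorem~\ref{t.led} to $\hf$, the $\sigma$-algebra generated by $x_0$, and the cocycle induced on $\cT/F\simeq E$.

For (u) we use $\hf^{-1}$ and the $\sigma$-algebra of $\eta$. The point to check is integrability. Define a norm on $E_\hx$ by
\[
|u|_\hx=\operatorname*{ess\,sup}_{\hy\in\eta(\hx)}\|H_{\hx,\hy}u\| .
\]
These norms are finite and invariant under holonomy. Choose measurably, on each atom, a holonomy invariant frame of $E$ in which $|\cdot|$ is comparable to the Euclidean norm, with a constant depending only on the dimension. In these frames $A^{-1}|_E$ is a matrix $M(\hx)$ that is constant on atoms, because $\hf^{-1}(\eta(\hx))\subset\eta(\hf^{-1}\hx)$.

This inclusion and lemma~\ref{l.partition}(c) give $|u|_\hx\le\sup\|A\|\cdot|A^{-1}u|_{\hf^{-1}\hx}$. So $\|M^{-1}\|$ is bounded. Hence $\log|\det M|$ is bounded from below. It differs by a coboundary from the integrable function $\log|\det A^{-1}|_E|$, so it is integrable. Since $\|M\|\le|\det M|\,\|M^{-1}\|^{\dim E-1}$, the function $\log\|M\|$ is integrable too.

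The cocycle $M$ is measurably cohomologous to $A^{-1}|_E$, so it has one exponent. By theorem~\ref{t.led}, the family $m$ is constant on atoms in our frames. Lemma~\ref{l.partition}(b) gives (u).
\end{proof}

\begin{remark}\label{r.one}
Suppose $\lambda_1=\lambda_k$ and $j=1$, so that $E$ is the whole tangent space. The cocycles induced by $M$ on exterior and symmetric powers, and on their duals, also have one exponent. Applying theorem~\ref{t.led} to Dirac masses, we see that every structure in $\Lambda^pT\PP^k$ or $\Sym^2T^*\PP^k$ given by a field of lines satisfies (u). Such a structure is therefore holomorphic.
\end{remark}

A probability $m$ on $\PP(\CC^r)$, $r\ge2$, determines one of two objects, measurably and equivariantly. If $m$ charges some proper subspace, consider the charged subspaces of least dimension. Those of largest mass among them form a \emph{finite family}. Otherwise $m$ has a \emph{barycenter}, which is a positive Hermitian form defined up to a factor \cite{KLM}. The barycenter also exists for the uniform measure on three or more points of $\PP^1$. By ergodicity, the same case occurs for almost every $m_\hx$.

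The next lemma removes the dependence on the past.

\begin{lemma}\label{l.span}
Let $S_\hx\subset\cV_{x_0}$ be an invariant measurable field of subspaces of a tensor bundle. Suppose that for typical $\hx$ there is a holomorphic subbundle near $x_0$, with fiber $S_\hx$ at $x_0$ and $S_{\hx[y]}$ at almost every $y$. Let $\bar S_x$ be the smallest subspace containing $S_\hx$ for $\hmu_x$-almost every $\hx$. Then $\bar S$ is a holomorphic structure.
\end{lemma}
\begin{proof}
We have $Df(x)\bar S_x\subset\bar S_{f(x)}$. By ergodicity $\dim\bar S_x$ is a constant $q$, so equality holds. For typical $x$, choose typical orbits $\hx^1,\dots,\hx^l$ through $x$ whose spaces span $\bar S_x$. Take $q$ holomorphic sections of the corresponding subbundles whose values at $x$ are independent. They remain independent near $x$, and they lie in $\bar S_y$ for almost every $y$. So they span $\bar S_y$.
\end{proof}

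The last ingredient is proved in section~\ref{s.rational}.

\begin{theorem}\label{t.rational}
Every holomorphic structure is rational.
\end{theorem}

\section{The proof of theorem A}

Take $j=1$, so that $E=T\PP^k$ and $F=0$. By proposition~\ref{p.su}, the measure $m_\hx$ depends only on $x_0$ and is invariant under holonomy. If it charges proper subspaces, its finite family is a holomorphic structure, and theorem~\ref{t.rational} gives a multi-distribution. When $k=2$ and the family has three or more lines, we take its barycenter instead.

So we may assume that there is an invariant measurable field $q_x$ of conformal classes of Hermitian forms, which satisfies (u).

Let $r\ge1$ be the least dimension of a real analytic submanifold of positive measure. By ergodicity, $\mu$ is carried by countably many such submanifolds, namely the images and preimages of one of them by local branches. Two of them have the same tangent space at almost every common point, because the other common points lie in countably many submanifolds of smaller dimension. This defines an invariant field of real subspaces $W_x\subset T_x$ of dimension $r$.

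\subsection{The case $r<2k$}
If $W\cap iW\ne0$ or $W+iW\ne T\PP^k$, we obtain an invariant field of proper complex subspaces. Otherwise $T_x=W_x\otimes\CC$. The complex bilinear extension of $\operatorname{Re}q_x|_{W_x}$ then spans an invariant line of non-degenerate forms in $\Sym^2T_x^*$. By remark~\ref{r.one} and theorem~\ref{t.rational}, $f$ preserves a distribution or a field of quadric cones. For $k=2$ these are a foliation and a $2$-web.

\subsection{The case $r=2k$}
Now a real analytic identity that holds on a subset of positive measure of a ball holds on the whole ball. We show that $f$ is a Latt\`es example.

Fix a typical $\hx$, and identify $(T_{x_0},q_{x_0})$ with Euclidean $\CC^k$. In charts, the maps $\varphi_n=Df^n(x_{-n})(g_n-x_{-n})$ satisfy $(D\varphi_n(y))^{-1}\to H_{\hx,y}$. So they converge to a holomorphic chart $\varphi$ with $D\varphi(y)=H_{\hx,y}^{-1}$. By (u), in this chart $q$ is the Euclidean conformal structure almost everywhere on a small ball $B$ centered at $x_0$. We take $B$ as in lemma~\ref{l.returns}.

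For $g\in\cG_n(B)$, the map $\tilde g=\varphi g\varphi^{-1}$ is conformal on a set of positive measure, hence everywhere. It multiplies the Euclidean K\"ahler form by a function, which is constant because the form is closed and $k\ge2$. A holomorphic matrix of constant Hilbert--Schmidt norm is constant. Thus $\tilde g$ is an affine similarity.

Fix $g_0\in\cG_N(B)$. After a translation, $\tilde g_0=\Lambda^{-1}$ with $\Lambda$ an expanding linear similarity. Then $\varphi^{-1}$ extends to a holomorphic map $\Phi:\CC^k\to\PP^k$ with $\Phi\circ\Lambda=f^N\circ\Phi$. Let $\Gamma$ be the group of complex similarities $\gamma$ such that $\Phi\circ\gamma=\Phi$. Since $\Phi$ is not constant, $\Gamma$ contains no contraction, so it consists of isometries. Since $\Phi$ is injective near $0$, the group is discrete. Moreover $\Lambda\Gamma\Lambda^{-1}\subset\Gamma$, and
\begin{equation}\label{e.deck}
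\Lambda^n\tilde g\in\Gamma\qquad\text{for all }g\in\cG_{Nn}(B),
\end{equation}
because $\Phi\Lambda^n\tilde g=f^{Nn}g\varphi^{-1}=\Phi$ on $\varphi(B)$.

By Bieberbach's theorem, $\Gamma$ acts cocompactly on an invariant real affine subspace. Let $L$ be its direction. Put $U_n=\bigcup_{g\in\cG_{Nn}(B)}g(B)$, so that $\mu(U_n)\ge c\mu(B)$ for large $n$. By \eqref{e.deck}, $\varphi(U_n)$ lies at distance $O(\|\Lambda\|^{-n})$ from $\Lambda^{-n}L$. Along a subsequence these subspaces converge to some $L_\infty$, and $\mu(B\cap\varphi^{-1}L_\infty)>0$. Since $r=2k$, we get $L=\CC^k$.

So the translations in $\Gamma$ form a lattice, which $\Lambda$ maps into itself. The map $\Phi$ descends to a generically finite map from a torus onto $\PP^k$. Comparing topological degrees gives $|\det\Lambda|^2=d^{kN}$, so $\Lambda$ has ratio $d^{N/2}$. By \eqref{e.deck}, $\|Df^{Nn}\|$ is comparable to $d^{Nn/2}$ on $U_n$. As $\mu(U_n)$ does not tend to zero, $\lambda_1=\frac12\log d$. By \cite{BD,Du}, $f$ is a Latt\`es example. \qed

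\section{The proof of theorem B}

Throughout this section $f$ is pinching and twisting.

\begin{lemma}\label{l.trivial}
If $s$ is a holomorphic structure, then $s(x)$ is invariant under $\GL(T_x)$ for almost every $x$.
\end{lemma}
\begin{proof}
The orbits of $\GL(k,\CC)$ on a Grassmannian of a rational representation are locally closed. By ergodicity, $s(x)$ belongs almost surely to one orbit $\mathcal O\simeq\GL(k,\CC)/G$. The holomorphic version of $s$ takes values in $\overline{\mathcal O}$, and in $\mathcal O$ off a proper analytic subset. So there is a ball $B$ as in lemma~\ref{l.returns} on which it takes values in $\mathcal O$.

Let $g\in\cG_n(B)$, with fixed point $p$. The branch $g$ preserves $s$ almost everywhere, hence everywhere. So $Df^n(p)$ fixes $s(p)$. By pinching, this matrix generates a Zariski dense subgroup of a maximal torus. We may thus assume that $G$ contains the diagonal matrices.

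The Lie algebra of $G$ is then spanned by the diagonal matrices and some elementary matrices. If $G\ne\GL(k,\CC)$, the identity component $G^0$ preserves a proper coordinate subspace, say of dimension $p'$. It preserves only finitely many subspaces of this dimension, and $G$ permutes them. This defines an equivariant algebraic map from $\mathcal O$ to finite families of $p'$-planes. Its composition with $s$ is a holomorphic structure. By theorem~\ref{t.rational}, this contradicts twisting.
\end{proof}

Suppose that $\lambda_j=\lambda_{j+1}$ for some $j$. For this $j$ we have $\dim E\ge2$. Recall that $\Lambda^j\CC^k$ is an irreducible representation.

\subsection{The measures $m_\hx$ do not charge proper subspaces}
Suppose they do, and let $V_1,\dots,V_N\subset E_\hx$ be the finite family of $m_\hx$. Let $S_\hx\subset\Sym^N\cT_{x_0}$ be spanned by the powers $v^N$ with $v\in\bigcup V_i$. By (u), lemma~\ref{l.span} applies to $S$. So $\bar S_x$ is invariant under $\GL(T_x)$, by lemma~\ref{l.trivial}.

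By (s), the proper subspaces $V_i+F_x$ of $\cT_x$ depend only on $x=x_0$. Take non-zero linear forms $\ell_i$ vanishing on them. The product $\ell_1\cdots\ell_N$ annihilates $\bar S_x$, so it vanishes on the $\GL(T_x)$-orbit of some $v\ne0$. This orbit is an irreducible variety that spans $\cT_x$, which is a contradiction.

\subsection{Conclusion of the proof}
By lemmas~\ref{l.span} and \ref{l.trivial}, $\bar E=\cT$. Take a typical $x$ and typical orbits $\hx^1,\dots,\hx^l$ through $x$ whose spaces $E$ span $\cT_x$. Choose a small ball $B$ centered at $x$, as in lemma~\ref{l.returns}, such that (u) holds on $B$ for these orbits and the images of the maps $H_{\hx^i,y}$ span $\cT_y$ for all $y\in B$.

Let $g\in\cG_N(B)$, with fixed point $p$, and trivialize $\cT$ over $B$. By pinching, $D=A^N(p)$ has a simple eigenvalue $\chi$ of strictly largest modulus. So $(D/\chi)^n$ converges to a projection $v\mapsto\ell(v)e_0$ of rank one. The differences $A^N(g^ny)-D$ are exponentially small. Formula \eqref{e.duhamel} and Gronwall's lemma then give
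\begin{equation}\label{e.rankone}
\chi^{-n}A^{Nn}(g^ny)\,v\longrightarrow\ell(v)\,e(y),
\end{equation}
where $e$ is a holomorphic section over $B$ with $e(p)=e_0$.

We claim that $e(y)\notin F_y$ on a set of positive measure. For $z\in\operatorname{supp}\mu$, let $\mathcal N_z$ be the set of values at $z$ of the local holomorphic sections of $\cT$ that lie in $F$ almost everywhere. Countably many sections suffice to describe these spaces, so $\mathcal N$ is measurable and $\mathcal N\subset F$ almost everywhere. The field $\mathcal N$ is invariant, so its dimension is constant almost everywhere. Sections whose values form a basis at a typical point span $\mathcal N$ almost everywhere nearby. Thus $\mathcal N$ is a holomorphic structure, and $\mathcal N=0$ by lemma~\ref{l.trivial}. Since $e\not\equiv0$, the claim follows.

Choose $i$ such that $\ell\circ H_{\hx^i,p}\ne0$, and a typical $y\in B$ with $e(y)\notin F_y$. By (s), (u) and invariance, $\bar m_y$ is the image of $m_{\hx^i}$ under each of the linear maps
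\[
\chi^{-n}A^{Nn}(g^ny)\circ H_{\hx^i,g^ny}:E_{\hx^i}\longrightarrow\cT_y/F_y .
\]
By \eqref{e.rankone} these converge to a map of rank one, and $m_{\hx^i}$ does not charge its kernel. Hence $\bar m_y$ is a Dirac mass. Since $\dim E\ge2$, this contradicts the previous subsection. \qed

\section{The proof of theorem C}

We use two results of Fakhruddin \cite{Fa}; for the second see also \cite{GT}.
\begin{enumerate}
\item[(F1)] Outside a countable union of proper subvarieties of $\mathcal H_d$, the map $f$ has no periodic subvariety of dimension between $1$ and $k-1$.
\item[(F2)] The variety $\mathcal P_n$ of pairs $(f,p)$, where $p$ has exact period $n$ and $1$ is not a multiplier, is irreducible.
\end{enumerate}

\begin{lemma}\label{l.twisting}
If $f$ has no periodic subvariety of dimension between $1$ and $k-1$, then $f$ is twisting.
\end{lemma}
\begin{proof}
Suppose $f$ preserves a multi-distribution $Y$. Let $\Delta$ be the finite union of the hypersurfaces around which $Y$ has non-trivial local monodromy. If this monodromy is trivial around $f(Z)$, then it is trivial around $Z$, because $f^*Y=Y$. So $f(\Delta)\subset\Delta$, and the hypothesis gives $\Delta=\emptyset$. As $\PP^k$ is simply connected, the sheets of $Y$ are single-valued. Thus an iterate $h=f^N$ preserves a saturated subsheaf $V\subset T\PP^k$ of rank $p$, with $0<p<k$. It is a subbundle outside a set of codimension two.

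Since $T\PP^k(-1)$ is generated by global sections, $\det(T\PP^k/V)=\mathcal O(a)$ with $a>0$. The map $\mathcal O(a)\to h^*\mathcal O(a)$ induced by $Dh$ must then vanish on some irreducible hypersurface $Z$. At a generic $x\in Z$, the space $Dh(T_x)+V_{h(x)}$ is proper. It contains the tangent hyperplane to $h(Z)$, because $h$ is finite. Hence $V$ is tangent to $h(Z)$. By invariance it is tangent to $h^n(Z)$ for all $n\ge1$. These hypersurfaces are distinct, by hypothesis.

We now recall the argument of Darboux and Jouanolou \cite{Jo}. In an affine chart, take polynomial vector fields $X_1,\dots,X_p$ in $V$ that generically span it, and equations $Q_n$ of the hypersurfaces. The quotients $X_b(Q_n)/Q_n$ are polynomials of bounded degree. So the closed forms $\sum c_n\,dQ_n/Q_n$ that vanish on $V$ make up a complex vector space of infinite dimension. Among them, choose a maximal family $\omega_1,\dots,\omega_s$ independent over the field of rational functions. Some other such form equals $\sum R_i\omega_i$ with a non-constant coefficient. Differentiating and contracting with $X_b$ gives $X_b(R_i)=0$.

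So the field $K$ of rational functions constant along $V$ has transcendence degree $t$, with $1\le t\le k-1$, and $h^*K\subset K$. Let $R$ be the map to $\CC^t$ given by a transcendence basis. Then $Dh$ preserves $\ker dR$. By lemma~\ref{l.returns}, there is a repelling periodic point at which $R$ is a submersion. The component of the level set of $R$ through this point is a periodic subvariety of dimension $k-t$. This is a contradiction.
\end{proof}

\begin{lemma}\label{l.pinching}
The pinching maps form a residual subset of $\mathcal H_d$ of full measure.
\end{lemma}
\begin{proof}
The projection $\mathcal P_n\to\mathcal H_d$ is a local biholomorphism, and $\mathcal P_n$ is a connected manifold by (F2). Consider the map $\mathcal P_n\to\CC^k$ given by the characteristic polynomial of $Df^n(p)$. Its image contains an open set, as one sees from the product maps $(z_1^d+c_1,\dots,z_k^d+c_k)$. So it is a submersion off a proper analytic subset.

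A non-trivial integer relation among the numbers $\log|\chi_i|$ confines the characteristic polynomial to a closed set of measure zero. The preimage of this set is closed and null in $\mathcal P_n$. Its projection to $\mathcal H_d$ is null and meagre. There are countably many periods and relations.
\end{proof}

\begin{proof}[Conclusion of the proof of theorem C]
By (F1), the two lemmas and theorem~\ref{t.B}, the spectrum is simple on a residual set of full measure. The measure $\mu$ depends continuously on $f$, so
\[
\lambda_1+\dots+\lambda_j=\inf_n\frac1n\int\log\|\Lambda^jDf^n\|\,d\mu
\]
is upper semicontinuous. The common continuity points of these $k$ functions form a residual set. A continuity point with simple spectrum has a neighborhood in which the spectrum is simple, and such points are dense.
\end{proof}

\section{The proof of theorem D}

Here $k=2$. Suppose first that $R\circ f=h\circ R$ for a pencil $R$. The generic fibers of $R$ all have the same degree. So $f$ maps each of them onto its image with degree $d$, and $\deg h=d$. It follows that $R_*\mu$ is a non-atomic measure with $h^*R_*\mu=d\,R_*\mu$, so it is the equilibrium measure of $h$. By the chain rule, its exponent is the exponent of $Df$ on $T\PP^2/\ker dR$. By \cite{L1,Z}, this number is $\frac12\log d$ if and only if $h$ is Latt\`es. Together with \eqref{e.bd}, this proves the ``if'' part.

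For the converse we may assume $\lambda_1>\lambda_2=\frac12\log d$. Take $j=1$, so that $E_\hx$ and $F_x$ are the two Oseledets lines. It is enough to find an invariant pencil with $\ker dR=E$.

Note that an invariant measurable finite family of lines is contained in $\{E_\hx,F_{x_0}\}$. Indeed, any other line would approach $E$ under iteration, contradicting recurrence.

\subsection{A product formula}
We identify $(1,1)$-forms with Hermitian forms. Locally $T_f=\tau\sigma$, where $\sigma$ is the trace measure and $\tau$ is a non-negative Hermitian form on covectors. We normalize so that $T_f\wedge\alpha=\langle\tau,\alpha\rangle\sigma$, with $\langle v\otimes\bar v,\alpha\rangle=\alpha(v)$.

\begin{lemma}\label{l.directed}
Suppose that on an open set $\tau$ is, $\sigma$-almost everywhere, a multiple of $v\otimes\bar v$, where $v$ is a smooth non-vanishing vector field. Then $\mu$ vanishes on this set.
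\end{lemma}
\begin{proof}
Let $T_\varepsilon$ be the mollification of $T_f$ at scale $\varepsilon$. The potentials converge uniformly, so $T_f\wedge T_\varepsilon\to\mu$. We have $|v(y)\wedge v(z)|^2=O(\varepsilon^2)$ when $|y-z|\le\varepsilon$. Hence the mass of $T_f\wedge T_\varepsilon$ on a compact set is $O(\varepsilon^{-2}\sup_y\sigma(B(y,\varepsilon)))$. By the Chern--Levine--Nirenberg inequality, this is bounded by a constant times the oscillation of the potential at scale $2\varepsilon$, which tends to zero.
\end{proof}

Take non-zero holonomy invariant sections $X$ of $E$ and $w$ of $\Lambda^2T\PP^2$, given by proposition~\ref{p.hol} with $j=1$ and $j=2$. The formula $X\wedge v=\theta_\hx(v)w$ defines a non-vanishing holomorphic $1$-form $\theta_\hx$ with kernel $E$. We scale it to have norm one at $x_0$. Replacing $\hx$ by a typical $\hx[y]$ multiplies it by a constant. Moreover $f^*\theta_{\hf\hx}=a(\hx)\theta_\hx$, where $a(\hx)$ is a constant and $\int\log|a|\,d\hmu=\lambda_2$.

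The next lemma is the product formula studied in \cite{DT,Ta}, and we claim no priority for it. The proof is the convexity argument of \cite{LY}.

\begin{lemma}\label{l.formula}
For typical $\hx$ there is a positive constant multiple $\alpha_\hx$ of $|\theta_\hx|^2$ such that $T_f\wedge\alpha_\hx=\mu$ near $x_0$.
\end{lemma}
\begin{proof}
Let $B$ and $\eta$ be as in lemma~\ref{l.partition}. Let $\Theta=\hf^{\,t}$ be the first return map to $S_B$, where $t=t(\hx)$. For $\hx\in S_B$, identify $\eta(\hx)$ with a subset of $B$. Let $I(\hx)$ and $J(\hx)$ be its masses for $\mu$ and for $T_f\wedge|\theta_\hx|^2$. Both are finite and positive, the second by lemma~\ref{l.directed}. Let $\mu^\eta$ and $\nu^\eta$ be the two normalized measures on the atom.

The cell $C=(\Theta^{-1}\eta)(\hx)$ is the image of $\eta(\Theta\hx)$ by an inverse branch of order $t$. Put $a_t=\prod_{i<t}a(\hf^i\hx)$. From $f^*\mu=d^2\mu$ and $f^*T_f=d\,T_f$ we get
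\[
\psi(\hx):=\frac{\nu^\eta(C)}{\mu^\eta(C)}=d^{\,t}|a_t|^{-2}\,\frac{(J/I)(\Theta\hx)}{(J/I)(\hx)} .
\]
The average of $\psi$ over each atom is at most $1$. So the coboundary fact and Kac's formula give $\int_{S_B}\log\psi\,d\hmu=\log d-2\lambda_2=0$. By Jensen's inequality, $\psi=1$ almost everywhere.

Iterating, $\nu^\eta$ and $\mu^\eta$ agree on the cells of $\Theta^{-n}\eta$ for all $n$. These cells shrink to points, so $\nu^\eta=\mu^\eta$. This proves the lemma on $S_B$, and invariance gives it almost everywhere.
\end{proof}

The constant in the lemma is unique. Hence $f^*\alpha_{\hf\hx}=d\,\alpha_\hx$, and $\alpha_{\hx[y]}=\alpha_\hx$ near $y$ for almost every $y$ close to $x_0$.

\subsection{The line $E$ does not depend on the past}
Let $\mathcal A_x$ be the real span of the forms $\alpha_\hx(x)$, for $\hmu_x$-almost every $\hx$. As in lemma~\ref{l.span}, its dimension is a constant $b\le4$. Also, near a typical $x$ it has almost everywhere a basis $\alpha_1,\dots,\alpha_b$ coming from $b$ typical orbits through $x$. These forms are real analytic and of rank one.

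Suppose $b\ge3$. Then the $\alpha_i$ have distinct kernels, so $\alpha_1+\alpha_2$ is positive definite near $x$. Since $T_f\wedge(\alpha_1+\alpha_2)=2\mu$, the current $T_f$ is absolutely continuous with respect to $\mu$ near $x$.

Let $\beta$ be the density, on all of $\PP^2$, of the part of $T_f$ that is absolutely continuous with respect to $\mu$. It satisfies $Df_*\beta=d\,\beta\circ f$ and $\langle\beta,\alpha_\hx\rangle=1$. If $\beta$ had rank two, the derivative would preserve a measurable conformal structure and $\lambda_1=\lambda_2$. So $\beta$ has rank one. It belongs to the affine space
\[
\mathcal S_y=\{\beta':\langle\beta',\alpha_\hy\rangle=1\text{ for $\hmu_y$-almost every }\hy\}.
\]
Near $x$, this space is defined by the $b$ equations $\langle\beta',\alpha_i\rangle=1$. We claim that $\beta$ agrees almost everywhere near $x$ with a real analytic field. For $b=4$ this is clear.

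For $b=3$, the space $\mathcal S_y$ is a line $\beta_0(y)+t\beta_1(y)$, with $\beta_0,\beta_1$ real analytic. We have $\det\beta_1\ne0$, for otherwise $\pm\beta_1=v\otimes\bar v$ with $v$ in the three kernels. Each real root of the quadratic polynomial $\det(\beta_0+t\beta_1)$ gives a form $v\otimes\bar v$ with $\alpha_\hy(v)=1$. The lines $\CC v$ form an invariant finite family that does not contain $E$. So they all equal $F$, and there is only one real root. This root is double, so it is the critical point of the polynomial, which is real analytic in $y$. The claim follows.

Thus $T_f=\beta\mu$ satisfies the hypothesis of lemma~\ref{l.directed} near $x$. This is impossible, because $x\in\operatorname{supp}\mu$.

Hence $b\le2$. The determinant has signature $(1,3)$ on Hermitian forms, so a plane contains at most two lines of degenerate forms. Therefore $E_\hx$ takes at most two values over a typical $x$. These values form an invariant family that does not contain $F_x$, so there is only one. By proposition~\ref{p.hol}, $E$ is then a holomorphic structure. By theorem~\ref{t.rational}, it is tangent to a foliation $\mathcal F$ preserved by $f$.

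\subsection{Conclusion of the proof}
It remains to find a rational first integral; compare \cite{FP}. The tangent sheaf of $\mathcal F$ is $\mathcal O(e)\subset T\PP^2$, so $e\le1$. The derivative gives a non-zero map $\mathcal O(e)\to\mathcal O(de)$, so $e\ge0$. If $e=1$, then $\mathcal F$ is a pencil of lines.

If $e=0$, then $\mathcal F$ is generated by a vector field $X$, given by a $3\times3$ matrix, and $Df\,X=c\,X\circ f$ with $c\in\CC^*$. For a polynomial lift $\tilde f$ of $f$ this reads
\[
D\tilde f(z)Xz=(cX+c')\tilde f(z)
\]
with $c'$ constant. By uniqueness of the Jordan decomposition, the semisimple and nilpotent parts of $X$ satisfy the same relation on $\PP^2$, with the same $c$. If both give non-zero vector fields, then both have exponent $\log|c|$, so they are parallel. We may therefore assume that $X$ is nilpotent or that $X=\operatorname{diag}(0,a_1,a_2)$.

If $X$ is nilpotent, or if $a_1,a_2$ are rationally dependent, then $X$ generates an algebraic one-parameter group and has a rational first integral. In the remaining case, distinct monomials of degree $d$ have distinct weights, so the components of $\tilde f$ are monomials. They have no common zero, so they are multiples of the $d$-th powers of the coordinates. Then $\lambda_1=\lambda_2$, which we have excluded.

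By L\"uroth's theorem, the field of first integrals of $\mathcal F$ is $\CC(R)$ for a pencil $R$. This field is invariant, so $R\circ f=h\circ R$ for some $h$. Since $\ker dR=E$, the exponent of $h$ is $\lambda_2=\frac12\log d$, and $h$ is a Latt\`es map. \qed

\begin{proof}[Proof of corollary~\ref{c.main}]
By lemma~\ref{l.twisting}, $f$ preserves no foliation and no $2$-web. Latt\`es examples are postcritically finite, so they have periodic curves. Apply theorems~\ref{t.A} and \ref{t.D}.
\end{proof}

\section{Holomorphic structures are rational}\label{s.rational}

We now prove theorem~\ref{t.rational}. The use of Siu's theorem to pass from a local analytic set to an algebraic one goes back, in dynamics, to arguments such as those of \cite{DS1,DFG}. Here we apply it to polynomial approximations of the structure.

By the Pl\"ucker embedding we may assume that $s$ is a field of lines. Let $\rho:\GL(k,\CC)\to\GL(V)$ be the representation that defines $\cV$. Choose a ball $B$ as in lemma~\ref{l.returns}, which is Euclidean in an affine chart, such that $s$ is spanned almost everywhere on $2B$ by a bounded non-vanishing holomorphic map $\zeta:2B\to V$. Let $\Gamma\subset\PP^k\times\PP(V)$ be the graph of $[\zeta]$ over $\frac12B$. For $g\in\cG_n(B)$, invariance gives
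\begin{equation}\label{e.inv}
[\rho(Df^n(gy))\,\zeta(gy)]=[\zeta(y)]
\end{equation}
for almost every $y\in B$, hence for every $y\in B$.

\begin{lemma}
The graph $\Gamma$ is contained in an irreducible algebraic variety $Y$ of dimension $k$.
\end{lemma}
\begin{proof}
Let $\zeta_n$ be the Taylor polynomial of $\zeta$ of degree $n^2$ at the center of $B$. Then $\|\zeta-\zeta_n\|=O(2^{-n^2})$ on $\frac12B$. Consider the rational map
\[
\Psi_n:\PP^k\dashrightarrow\PP^k\times\PP(V),\qquad\Psi_n(z)=\big(f^n(z),[\rho(Df^n(z))\,\zeta_n(z)]\big).
\]
After the Segre embedding, it is given by polynomials of degree $O(d^n+n^2)=O(d^n)$. So the $k$-dimensional cycle $Z_n=(\Psi_n)_*[\PP^k]$ has degree $O(d^{kn})$. A subsequence of $d^{-kn}Z_n$ converges to a positive closed current $Z$ of bidimension $(k,k)$.

Let $g\in\cG_n(B)$. We have $\|Df^n\|\le C^n$, and $\|Dg\|\le C$ on $\frac12B$ by the Cauchy estimates. Hence $\|\rho(Df^n(gy))^{\pm1}\|\le C_1^n$ for $y\in\frac12B$. By \eqref{e.inv}, the set $\Psi_n(g(\frac12B))$ is a holomorphic graph over $\frac12B$ at distance $O(C_1^{2n}2^{-n^2})$ from $\Gamma$.

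The sets $g(\frac12B)$ are disjoint, so $Z_n$ dominates the sum of these graphs. There are at least $c\,d^{kn}$ of them. Thus $Z\ge c[\Gamma]$ over $\frac12B$, and the Lelong numbers of $Z$ are at least $c$ on $\Gamma$. By Siu's theorem \cite{Siu}, the set where they are at least $c$ is analytic of dimension at most $k$. By Chow's theorem it is algebraic. Take its component that contains $\Gamma$.
\end{proof}

It remains to see that the projection $Y\to\PP^k$ has degree $N=1$. Fix $n$ with $\cG_n(B)\ne\emptyset$, and put $h=f^n$. By \eqref{e.inv}, the lift of $h$ to $\PP(\cV)$ maps an open part of $\Gamma$ onto $\Gamma$. So it induces a dominant rational map $\tilde h$ of a resolution $\tilde Y$ of $Y$, with $\pi\circ\tilde h=h\circ\pi$, where $\pi:\tilde Y\to\PP^k$ is the projection.

A generically finite semiconjugacy preserves dynamical degrees \cite{DN}. Hence the topological degree of $\tilde h$ is strictly larger than its other dynamical degrees. By Guedj's theorem \cite{Gu}, the normalized pull-backs by $\tilde h^m$ of any smooth probability measure converge to a mixing measure. Start from the normalized pull-back by $\pi$ of the Fubini--Study volume. Off the branch locus, the limit is the measure $\tilde\mu$ that projects to $\mu$ and is uniform on the $N$ points of each fiber. As $\tilde\mu$ is a probability, it is the limit, and so it is ergodic.

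The set of $x$ with $s(x)\in Y_x$ is $h$-invariant and has positive measure, so it has full measure. The graph of $s$ is then a $\tilde h$-invariant set of $\tilde\mu$-measure $1/N$. Therefore $N=1$, and $s$ is rational. \qed

\section{Further questions}

\subsection{Removing the pinching condition}
For $k\ge3$ we do not classify the maps with a multiple exponent, except for the necessary condition that theorem~\ref{t.A} gives when all the exponents coincide. Theorem~\ref{t.B} uses pinching to exclude real forms of the linear group. \emph{Does every endomorphism with no periodic subvariety of intermediate dimension have simple spectrum?} For $k=2$ the answer is yes, by corollary~\ref{c.main}.

\subsection{Minimal exponents in higher dimension}
Theorem~\ref{t.rational} holds in every dimension, but the proof of theorem~\ref{t.D} uses the geometry of $2\times2$ Hermitian forms. \emph{If exactly $l$ exponents equal $\frac12\log d$, does $f$ have a Latt\`es factor of dimension $l$?}

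\end{document}
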